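\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}

\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Recurrences for coefficients of univalent functions]{Recurrences and Hankel determinants for the coefficients of univalent functions}
\author{Claude}
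\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the least exponent $\alpha_m$ such that the Taylor coefficients of every univalent function satisfy, near the index $n$, a linear recurrence of order $m$ with error $O(n^{\alpha_m+\eps})$.
This answers a question of Pommerenke, Problem 6.13 in Hayman's collection.
For $m\le 3$ the exponent is $2/(m+1)-1$, and it is attained.
For $m\ge4$ it is strictly larger than $2/(m+1)-1$, and is an explicit rational function of the Carleson--Jones constant.
The same method gives the exact growth exponent of the Hankel determinants of every order, which is Problem 6.14.
\end{abstract}
\maketitle

\section{Introduction}

A univalent function cannot be large in many directions at once, and this forces relations between its neighboring Taylor coefficients.
Let $S$ be the class of univalent functions $f(z)=z+a_2z^2+\cdots$ on the unit disk $\D$.
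Although $a_n$ may be as large as $n$, Hayman \cite{Hayman63} proved that $|a_{n+1}|-|a_n|$ is bounded by an absolute constant.
Pommerenke \cite{Pom66} found that longer relations hold with greater accuracy: given $f\in S$ and positive integers $k,m,n$, there are numbers $c_0,\dots,c_m$ with $c_0=1$ and $|c_m|\ge4^{-m}$ such that
\begin{equation}\label{eqnProblem}
|c_0a_{n+j}+c_1a_{n+j+1}+\cdots+c_ma_{n+j+m}|\le Kn^{\alpha_m},\qquad 0\le j\le k,
\end{equation}
where $K$ does not depend on $n$, and the exponent $\alpha_m$ is negative for large $m$.
Problem 6.13 of Hayman's 1967 collection asks for the best possible values of $\alpha_m$ (see \cite{HL19}).
Problem 6.14 is the corresponding question for the determinants of the Hankel matrices
$$
H_N(n)=(a_{n+i+j})_{0\le i,j<N}.
$$

Pommerenke improved his exponents for large $m$ in \cite{Pom67b}, but to our knowledge the best value was not known for any $m\ge2$.
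For determinants, he showed that $2-N$ is the best exponent among starlike functions \cite{Pom66}, and that $\det H_N(n)=O(n^{3/2-(1/2+\beta)N})$ for $f\in S$ and $N\ge2$, with a small absolute constant $\beta>0$ \cite{Pom67a}.
Related estimates for mean valent functions are due to Hayman \cite{Hayman68} and Lucas \cite{Lucas69}.

We solve both problems.
The answers involve the \emph{Carleson--Jones constant}
$$
\gamma=\sup_g\ \limsup_{\rho\to1}\frac{\log\int_0^{2\pi}|g'(\rho e^{i\theta})|\,d\theta}{\log(1/(1-\rho))},
$$
where $g$ runs over the bounded univalent functions on $\D$.
It satisfies
\begin{equation}\label{eqnGamma}
0.23<\gamma\le\tfrac14 .
\end{equation}
The lower bound is due to Beliaev and Smirnov \cite{BS10}.
The upper bound was proved recently by Binder, Ivrii, Prause and Smirnov \cite{BIPS26}, building on OpenAI's proof of Brennan's conjecture.
Put
$$
\alpha_m=
\begin{cases}
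\dfrac{2}{m+1}-1, & m=1,2,3,\\[3mm]
\gamma-1+\Big(\dfrac12-\gamma\Big)\Big(\dfrac{2-\gamma}{2+\gamma}\Big)^{2(m-3)}, & m\ge4,
\end{cases}
$$
and
$$
\omega_N=6-4\sqrt2-(N-2)(1-\gamma),\qquad N\ge2 .
$$
We write $s_{\min}$ for the least singular value of a matrix, and give $S$ the topology of locally uniform convergence.
Theorems \ref{thmUpper} and \ref{thmSharp} below combine to give the following statement.

\begin{thmalpha}\label{thmMain}
Let $m\ge1$, $N\ge2$ and $\eps>0$.
\begin{enumerate}
\item For every $f\in S$ and $n\ge1$ there is a polynomial $c_0+c_1z+\cdots+c_mz^m$ of degree $m$, with $c_0=1$ and all zeros on the unit circle, such that
$$
\Big|\sum_{i=0}^m c_ia_{n+j+i}\Big|\le K(m,\eps)\,n^{\alpha_m+\eps},\qquad 0\le j\le n.
$$
If $m\le3$, this holds with $\eps=0$.
\item For every $f\in S$ and $n\ge1$ we have $|\det H_N(n)|\le K(N,\eps)\,n^{\omega_N+\eps}$.
\item For all $f$ in a residual subset of $S$,
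$$
\limsup_{n\to\infty}\frac{\log s_{\min}(H_{m+1}(n))}{\log n}=\alpha_m,\qquad
\limsup_{n\to\infty}\frac{\log|\det H_N(n)|}{\log n}=\omega_N .
$$
\end{enumerate}
In particular, when $k\ge m$ no exponent smaller than $\alpha_m$ is possible in \eqref{eqnProblem}, even if $K$ may depend on $f$ and the condition on $c_m$ is dropped.
\end{thmalpha}

The case $m=1$ of (1) is Hayman's theorem.
The next two cases give the errors $O(n^{-1/3})$ and $O(n^{-1/2})$, and in all three cases the symmetric Koebe function $z(1-z^{m+1})^{-2/(m+1)}$ has the extremal order of growth.
The pattern ends there, since
$$
\alpha_4=-\frac35+\frac{(9\gamma-2)^2}{10(2+\gamma)^2}\in(-0.6,\,-0.5987).
$$
The exact value of $\gamma$ is unknown, and we do not determine it.
Its appearance cannot be avoided, because either of the numbers $\alpha_4$ and $\omega_3$ determines $\gamma$.

The nearly extremal domains consist of $m+1$ channels running towards infinity.
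A channel may stop early and end in a fractal piece of boundary, which leaves more room for the remaining channels, and this becomes profitable once there are five of them.
A competition between growth at infinity and bounded fractal behavior is already present in Makarov's formula for the integral means spectrum of $S$ \cite{Makarov99}.
The idea of multiplying by a polynomial which vanishes where $f$ is large goes back to Goluzin and is used in \cite{Hayman63,Lucas69,Pom66}.
We choose the zeros by minimizing an integral of $|f'|$, and we compare measures rather than points of large modulus.

In Section \ref{secLength} we express the coefficients of $f$ through the length measure of an image curve.
Section \ref{secUpper} contains the upper bounds.
In Section \ref{secSharp} we construct the domains which show that they are sharp.

\section{Coefficients and the length of image curves}\label{secLength}

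Let $\T$ be the unit circle, and let $\Sigma$ be the class of univalent functions $G(\zeta)=\zeta+O(1/\zeta)$ on $\{|\zeta|>1\}$.
Besides \eqref{eqnGamma}, we use only the following property of $\gamma$.
It is due to Carleson and Jones \cite{CJ92} and rests on fractal approximation, for which see also \cite[\S5]{Makarov99} and \cite{BS10}.

\begin{Theorem}[Carleson--Jones]\label{thmCJ}
As $\eta\to0$, both
$$
\sup_g\int_\T|g'((1-\eta)\zeta)|\,|d\zeta|\qquad\text{and}\qquad\sup_{G\in\Sigma}\int_\T|G'((1+\eta)\zeta)|\,|d\zeta|
$$
equal $\eta^{-\gamma+o(1)}$, where $g$ runs over the univalent maps of $\D$ into itself with $g(0)=0$.
\end{Theorem}

The classical growth and distortion theorems \cite{Duren83} will be used freely.
The hyperbolic metric is normalized to have density $2/(1-|z|^2)$ on $\D$.
The letters $C$ and $c$ denote positive constants which depend on neither $f$ nor $n$.
We always take $n$ to be large, since the bounds in Theorem \ref{thmMain} are trivial for bounded $n$.

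For $f\in S$, put
$$
r=e^{-1/n},\qquad d\mu(\zeta)=d\mu_{f,n}(\zeta)=|f'(r\zeta)|\,\frac{|d\zeta|}{2\pi}\quad\text{on }\T .
$$
The coefficients of index comparable to $n$ are controlled by $\mu$, and they can be perturbed by as much as $\mu$ allows.
The second of these facts is a form of the modification method of \cite{CJ92} (see also \cite{MP97}).

\begin{Proposition}\label{propLinear}
There is an absolute constant $C_0$ with the following properties.
\begin{enumerate}
\item There is a function $\psi$ on $\T$ with $\|\psi\|_\infty\le C_0$ such that
$$
a_k=\frac1n\int\bar\zeta^k\psi\,d\mu,\qquad n\le k\le3n.
$$
\item For every $\psi$ with $\|\psi\|_\infty\le1/C_0$ there is a function in $S$ whose $k$-th coefficient equals $r^{k-1}a_k$ for $k\le n/2$, and equals
$$
r^{k-1}a_k+\frac1n\int\bar\zeta^k\psi\,d\mu\qquad\text{for } n\le k\le3n.
$$
\end{enumerate}
\end{Proposition}

\begin{proof}
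Let $g(z)=f(rz)/r$.
Since $(1-|z|^2)|f''/f'|\le6$, integration along hyperbolic geodesics gives
$$
|g'(e^{i(\theta+t)})|\le C(1+n|t|)^6|g'(e^{i\theta})|.
$$
For $\chi\in C_c^\infty(\frac12,4)$ and $\psi\in L^\infty(\T)$, consider the polynomial
$$
u(z)=\frac1n\sum_k\chi(k/n)\,z^k\int\bar\zeta^k\psi\,d\mu .
$$
On $\T$, the function $nu$ is the convolution of $\psi|g'|$ with the kernel $\sum_k\chi(k/n)e^{ikt}$, whose modulus is at most $C_\chi n(1+n|t|)^{-8}$ for $|t|\le\pi$.
The same is true of $zu'$, with $x\chi(x)$ in place of $\chi(x)$.
Hence
\begin{equation}\label{eqnU}
n|u|+|u'|\le C_\chi\|\psi\|_\infty|g'|
\end{equation}
on $\T$.
As $g'$ has no zeros, the maximum principle extends \eqref{eqnU} to $\D$.

For (1), form $u$ from $\psi_0=\zeta g'/|g'|$ and from a function $\chi$ equal to $e^x/x$ on $[1,3]$.
We have $\int\bar\zeta^k\psi_0\,d\mu=kr^{k-1}a_k$, so the $k$-th coefficient of $ru$ is $a_k$ for $n\le k\le 3n$.
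Thus $\psi=nru/|g'|$ has the required properties.

For (2), take $\chi=1$ on $[1,3]$.
Then $g+u$ has the stated coefficients, and we must show that it is univalent.
If $C_0$ is large, \eqref{eqnU} gives $n|u|+|u'|\le|g'|/30$.
Let $z\ne w$ be points of $\D$ with $|g'(z)|\ge|g'(w)|$, and note that $g$ is univalent on the disk of radius $1/n$ about $z$.
If $|z-w|\le1/(2n)$, the growth and distortion theorems give
$$
|g(z)-g(w)|\ge\tfrac49|g'(z)||z-w|>\tfrac{12}{30}|g'(z)||z-w|\ge|u(z)-u(w)|.
$$
Otherwise the one-quarter theorem gives
$$
|g(z)-g(w)|\ge\frac{|g'(z)|}{8n}>|u(z)|+|u(w)| . \qedhere
$$
\end{proof}

\section{Recurrences, determinants and logarithmic energy}\label{secUpper}

\begin{Theorem}\label{thmUpper}
Statements (1) and (2) of Theorem \ref{thmMain} hold.
\end{Theorem}

We will show that if either estimate failed, there would be $N$ measures on $\T$ on which $|f|$ is too large compared with their logarithmic energies.
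The proof occupies the rest of this section.
Put
$$
h(\zeta)=\log|f(r\zeta)|,\qquad\kappa(\zeta,\zeta')=\log\frac{2}{|1-r^2\zeta\overline{\zeta'}|},\qquad L=\log\frac2{1-r^2}.
$$
Then $L=\log n+o(1)$, $0\le\kappa\le L$, and $e^{-\kappa(\zeta,\zeta')}$ is comparable to $|\zeta-\zeta'|+1/n$.
For positive measures on $\T$ we write $I(\sigma,\sigma')=\iint\kappa\,d\sigma\,d\sigma'$.

\begin{Lemma}\label{lemEnergy}
Every finite positive measure $\sigma$ on $\T$ satisfies
$$
\iint\min\big(h(\zeta),h(\zeta')\big)\,d\sigma(\zeta)\,d\sigma(\zeta')\le2I(\sigma,\sigma)+C\sigma(\T)^2 .
$$
\end{Lemma}

\begin{proof}
For $z=r\zeta$ and $w=r\zeta'$ let
$$
Q(\zeta,\zeta')=\left|\frac{1/f(z)-1/f(w)}{1/z-1/w}\right| ,
$$
extended by continuity to the diagonal.
Goluzin's inequality \cite[\S4.4]{Duren83}, applied to $1/f(1/z)$, gives
$$
-\sum_{i,j}x_ix_j\log Q(\zeta_i,\zeta_j)\le\sum_{i,j}x_ix_j\log\frac1{|1-r^2\zeta_i\overline{\zeta_j}|}
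$$
for all $\zeta_i\in\T$ and real $x_i$.
By weak approximation, $-\iint\log Q\,d\sigma\,d\sigma\le I(\sigma,\sigma)$.
It remains to check that
$$
\log Q(\zeta,\zeta')\le\kappa(\zeta,\zeta')-\min\big(h(\zeta),h(\zeta')\big)+C.
$$
If $|z-w|\ge1/n$, this is the triangle inequality.
If $|z-w|<1/n$, we have $|f'/f|\le Cn$ on the segment $[z,w]$.
Thus $|(1/f)'|\le Cn/|f(z)|$ on that segment, and the claim follows again.
\end{proof}

The constant $\gamma$ enters through a bound on how much $\mu$ can concentrate.

\begin{Lemma}\label{lemLocal}
Let $y>\gamma$. For every arc $J\subset\T$ of length $|J|\ge1/n$,
$$
\int_Je^{-h}\,d\mu\le C(n|J|)^y .
$$
\end{Lemma}

\begin{proof}
For $\Im w>0$ and $z=e^{iw}$, let $F(w)=iw+\log(f(z)/z)$.
Since $e^{F(w)}=f(e^{iw})$ and $F(w+2\pi)=F(w)+2\pi i$, the function $F$ is univalent.
Moreover $|F'(w)|=|zf'(z)/f(z)|\le1+2/\Im w$.

Write $J=\{e^{ix}:|x-x_0|\le\ell/2\}$.
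Fix a conformal map $\varphi$ of $\D$ onto the half-disk $\{|w|<4,\ \Im w>0\}$, and set
$$
g(z)=F\Big(x_0+\frac i{2n}+\ell\varphi(z)\Big)-F(x_0+i\ell).
$$
This function is univalent, and integrating $F'$ vertically and then horizontally gives $|g|\le C\log(2n\ell)$.
Let $R$ be the rectangle $|\Re w-x_0|\le\ell$, $\frac3{4n}\le\Im w\le\frac5{4n}$.
By Schwarz reflection, at the points $z$ corresponding to $R$ the derivative $|\varphi'(z)|$ is comparable to $1$, and $1-|z|$ is comparable to $1/(n\ell)$.
The sub-mean value property and Theorem \ref{thmCJ} now yield, for $\gamma<y'<y$,
\begin{align*}
\int_Je^{-h}\,d\mu\le Cn\int_R|F'|\,dA
&\le Cn\ell\int_{c\le n\ell(1-|z|)\le C}|g'|\,dA\\
&\le C(n\ell)^{y'}\log(2n\ell). \qedhere
\end{align*}
\end{proof}

It follows that a set of large measure either contains points where $|f|$ is large, or carries a measure of small energy.

\begin{Lemma}\label{lemSpread}
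Let $y>\gamma$, let $E\subset\T$ be a Borel set, and let $v>0$ be a Borel function with $\int_Ev\,d\mu\ge1$.
Then there are a probability measure $\sigma$ carried by $E$ and a number $t\in[0,1]$ such that $I(\sigma,\sigma)=tL$ and
$$
h+\log v\ge-y(1-t)L-C\qquad\sigma\text{-almost everywhere}.
$$
The constant depends only on $y$.
\end{Lemma}

\begin{proof}
If $h+\log v>0$ at some point of $E$, take the unit mass at that point and $t=1$.
Otherwise, for integers $k\ge1$ let $E_k$ be the part of $E$ on which $-k<h+\log v\le1-k$.
With $d\nu=e^{-h}d\mu$ we have $\sum_ke^{1-k}\nu(E_k)\ge1$.
Fix $\gamma<y'<y$.
Since $y'/y<1$, there is a $k$ with $\nu(E_k)\ge ce^{ky'/y}$.
Let $\sigma$ be the normalized restriction of $\nu$ to $E_k$, and put $t=I(\sigma,\sigma)/L$.

For $s\ge0$ and $\zeta\in\T$, the set where $L-\kappa(\zeta,\cdot)\le s$ lies in an arc of length at most $Ce^s/n$.
By Lemma \ref{lemLocal}, its $\sigma$-measure is at most $Ce^{y'(s-k/y)}$.
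Therefore
$$
(1-t)L=\iint(L-\kappa)\,d\sigma\,d\sigma\ge\int_0^{k/y}\big(1-Ce^{y'(s-k/y)}\big)\,ds\ge\frac ky-C,
$$
which is the assertion.
\end{proof}

The sets to which we apply Lemma \ref{lemSpread} come from linear algebra.
Let $\cP_N$ denote the space of polynomials of degree less than $N$.

\begin{Lemma}\label{lemSelect}
Let $\nu$ be a finite positive measure on $\overline\D$ with infinite support, and let $q\in\{1,2\}$.
Give $\cP_N$ the norm of $L^q(\nu)$, and let $\Lambda(z)$ be the norm of evaluation at $z$.
Then $\|\Lambda\|_{L^q(\nu)}\le N$.
Moreover, there are Borel sets $E_1,\dots,E_N$ in the support of $\nu$ such that
$$
\int_{E_j}\Lambda^q\,d\nu\ge c\qquad\text{and}\qquad\max_j\frac{|p(z_j)|}{\Lambda(z_j)}\ge c\|p\|
$$
for all $p\in\cP_N$ and all choices of $z_j\in E_j$. Here $c>0$ depends only on $N$.
\end{Lemma}

\begin{proof}
If $e_1,\dots,e_N$ is an Auerbach basis, then $\Lambda\le\sum|e_i|$, which gives the first claim.
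Consequently, for every $p$ of norm one,
$$
\int_{\{|p|\ge\Lambda/2N\}}\Lambda^q\,d\nu\ge\int_{\{|p|\ge\Lambda/2N\}}|p|^q\,d\nu\ge1-2^{-q}\ge\tfrac12 .
$$
The functionals $\ell_z(p)=p(z)/\Lambda(z)$ lie on the unit sphere of the dual space.
Given $0<\eta<1$, partition this sphere into at most $(C/\eta)^{2N}$ Borel pieces of diameter at most $\eta$.

We choose $p_j$, $E_j$ and $w_j\in E_j$ inductively.
Let $p_j$ have norm one and vanish at $w_1,\dots,w_{j-1}$.
Let $E_j$ be a subset of $\{|p_j|\ge\Lambda/2N\}$ on which $\ell_z$ stays in a single piece and for which $\int_{E_j}\Lambda^q\,d\nu\ge\frac12(\eta/C)^{2N}$, and let $w_j$ be any point of $E_j$.

The matrix $(\ell_{w_i}(p_j))$ is triangular, its entries have modulus at most $1$, and its diagonal entries have modulus at least $1/2N$.
So the $p_j$ form a basis, and $\|p\|\le K\max_i|\ell_{w_i}(p)|$ for all $p$, where $K\ge1$ depends on $N$ but not on $\eta$.
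Take $\eta=1/2K$.
Then $\max_i|\ell_{z_i}(p)|\ge\|p\|/2K$ whenever $z_i\in E_i$.
\end{proof}

Finally, we record the weights which will be used both here and in Section \ref{secSharp}.
For positive numbers $x_1,\dots,x_N$ we always write $X_j=x_1+\cdots+x_j$ and $X_0=0$.
If $u_1\ge\cdots\ge u_N$, then
\begin{equation}\label{eqnMin}
\sum_{i,j}x_ix_j\min(u_i,u_j)=\sum_j(X_j^2-X_{j-1}^2)u_j .
\end{equation}
Given $0<y<\frac12$ and $N=m+1$, put
\begin{equation}\label{eqnDelta}
l=\min(N,4),\qquad\tau=\frac{2+y}{2-y},\qquad\delta(y)=\Big(\frac2l-y\Big)\tau^{-2(N-l)},
\end{equation}
so that $\alpha_m=\gamma+\delta(\gamma)-1$.
The weights for the recurrence problem are
\begin{equation}\label{eqnWeights}
x_1=\cdots=x_l=1,\qquad X_j=\tau X_{j-1}\quad(j>l).
\end{equation}
The last condition is equivalent to $2x_j=y(X_j+X_{j-1})$.

\begin{proof}[Proof of Theorem \ref{thmUpper}]
Fix $y$ with $\gamma<y\le2/7$, which is possible by \eqref{eqnGamma}.

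We begin with (1).
Let $\cE$ be the minimum of $\int|p|\,d\mu$ over all polynomials $p(z)=\prod_{i=1}^m(z-\xi_i)$ with $\xi_i\in\T$.
For a minimizer, define the $c_i$ by $\sum c_iz^i=\prod(1-\xi_iz)$.
By Proposition \ref{propLinear}(1), for $0\le j\le n$,
$$
\Big|\sum_ic_ia_{n+j+i}\Big|=\frac1n\Big|\int\bar\zeta^{\,n+j}\prod_i(1-\xi_i\bar\zeta)\,\psi\,d\mu\Big|\le\frac{C_0\cE}n .
$$
The function $y+\delta(y)$ is continuous, and it equals $2/(m+1)$ when $m\le3$.
So it suffices to prove that
\begin{equation}\label{eqnGoal}
\cE\le Cn^{y+\delta(y)} .
\end{equation}

Apply Lemma \ref{lemSelect} to $\mu$, with $q=1$ and $N=m+1$.
Given points $\zeta_i\in E_i$, the polynomial $\prod_{i\ne j}(z-\zeta_i)$ has norm at least $\cE$, and hence
\begin{equation}\label{eqnSeparated}
c\,\cE\Lambda(\zeta_j)\le\prod_{i\ne j}|\zeta_j-\zeta_i|\le C\exp\Big(-\sum_{i\ne j}\kappa(\zeta_j,\zeta_i)\Big).
\end{equation}
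In particular the sets $E_j$ are disjoint.
Lemma \ref{lemSpread}, applied to $E_j$ and $v=\Lambda/c$, gives measures $\sigma_j$ and numbers $t_j$.
We relabel so that $t_1\ge\cdots\ge t_N$.

For $i<j$, let $T_{ij}(\zeta)$ equal $\sup_{E_j}\kappa(\zeta,\cdot)$ for $\zeta\in E_i$, equal $\sup_{E_i}\kappa(\zeta,\cdot)$ for $\zeta\in E_j$, and vanish elsewhere.
Put $T=\sum_{i<j}T_{ij}$, and define $d$ by $\log\cE=(y+d)L$.
The points in \eqref{eqnSeparated} may be chosen independently, so $\log\Lambda\le-T-\log\cE+C$ on each $E_j$.
Therefore
\begin{equation}\label{eqnHeight}
h\ge T+(d+yt_j)L-C\qquad\sigma_j\text{-almost everywhere}.
\end{equation}

Let $\sigma=\sum x_j\sigma_j$, with the weights \eqref{eqnWeights}.
For $i<j$, the inequality $(a+b)^2\ge4ab$ gives
\begin{align*}
\iint\min\big(T_{ij}(\zeta),T_{ij}(\zeta')\big)\,d\sigma\,d\sigma
&=\int_0^\infty\big(x_i\sigma_i\{T_{ij}>s\}+x_j\sigma_j\{T_{ij}>s\}\big)^2\,ds\\
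&\ge4x_ix_j\iint\min\big(T_{ij}(\zeta),T_{ij}(\zeta')\big)\,d\sigma_i\,d\sigma_j\\
&\ge4x_ix_jI(\sigma_i,\sigma_j).
\end{align*}
A minimum of sums is at least the sum of the minima.
So by \eqref{eqnHeight} and \eqref{eqnMin}, the left side of the inequality in Lemma \ref{lemEnergy} is at least
$$
4\sum_{i<j}x_ix_jI(\sigma_i,\sigma_j)+dLX_N^2+yL\sum_j(X_j^2-X_{j-1}^2)t_j-C .
$$
The right side is at most
$$
4\sum_{i<j}x_ix_jI(\sigma_i,\sigma_j)+2L\sum_jx_j^2t_j+C .
$$
The mutual energies cancel, and we are left with
$$
dX_N^2\le\sum_jt_jx_j\big(2x_j-y(X_j+X_{j-1})\big)+\frac CL .
$$
The terms with $j>l$ vanish.
For $j\le l$ the coefficient of $t_j$ is $2-(2j-1)y$, which is nonnegative because $y\le2/7$.
Since $t_j\le1$, we get $dX_N^2\le2l-yl^2+C/L$.
As $X_N=l\tau^{N-l}$, this says that $d\le\delta(y)+C/L$, which is \eqref{eqnGoal}.

We turn to (2).
Let $\Delta=\prod_{i<j}(\zeta_j-\zeta_i)$, and let $D$ be the Gram determinant of $1,z,\dots,z^{N-1}$ in $L^2(\mu)$.
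Proposition \ref{propLinear}(1) and Andr\'eief's identity give
$$
|\det H_N(n)|=\frac1{n^NN!}\Big|\int_{\T^N}\overline\Delta^{\,2}\prod_j\psi(\zeta_j)\,d\mu(\zeta_j)\Big|\le\frac{C_0^ND}{n^N}.
$$
Apply Lemma \ref{lemSelect} with $q=2$.
If $(p_i)$ is an orthonormal basis of $\cP_N$ and $\zeta_j\in E_j$, then all singular values of the matrix $(p_i(\zeta_j)/\Lambda(\zeta_j))$ are at least $c$.
Since $|\det(p_i(\zeta_j))|^2=|\Delta|^2/D$, it follows that
\begin{equation}\label{eqnGram}
\log D\le-2\sum_j\log\Lambda(\zeta_j)-2\sum_{i<j}\kappa(\zeta_i,\zeta_j)+C .
\end{equation}

The growth theorem gives $|h|\le2L+C$.
We may therefore shrink $E_j$ so that $|h-h_j|\le1$ on $E_j$ for some number $h_j$, while $\int_{E_j}\Lambda^2\,d\mu\ge c/L$.
Relabel so that $h_1\ge\cdots\ge h_N$.
Let $\sigma_j$ and $t_j$ be given by Lemma \ref{lemSpread} with $v=L\Lambda^2/c$.
Integrating \eqref{eqnGram} against $\sigma_1\otimes\cdots\otimes\sigma_N$, we obtain
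$$
\log D\le\sum_j\big(h_j+y(1-t_j)L\big)-2\sum_{i<j}I(\sigma_i,\sigma_j)+N\log L+C .
$$
This time take $x_j=\sqrt j-\sqrt{j-1}$, so that $X_j^2-X_{j-1}^2=1$.
By \eqref{eqnMin} and Lemma \ref{lemEnergy},
$$
\sum_jh_j\le2L\sum_jx_j^2t_j+4\sum_{i<j}x_ix_jI(\sigma_i,\sigma_j)+C .
$$
For $i<j$ we have $4x_ix_j\le4(\sqrt2-1)<2$, and hence
$$
\log D\le L\sum_j\max(2x_j^2,y)+N\log L+C .
$$
Now $2x_1^2=2$ and $2x_2^2=6-4\sqrt2>y$, while $2x_j^2\le10-4\sqrt6<0.23$ for $j\ge3$.
Thus the last sum equals $8-4\sqrt2+(N-2)y$, and (2) follows by taking $y$ close to $\gamma$.
\end{proof}

\section{Channel domains and sharpness of the exponents}\label{secSharp}

\begin{Theorem}\label{thmSharp}
Statement (3) of Theorem \ref{thmMain} holds.
\end{Theorem}

We first construct functions for which $\mu$ has large mass near $N$ separated points.
We then perturb them, using Proposition \ref{propLinear}(2), to rule out cancellation in the Hankel matrix.
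The construction depends on numbers $\beta_1\ge\cdots\ge\beta_N\ge0$ and $x_1,\dots,x_N>0$, where $N\ge2$.
The $j$-th channel will reach out to a distance of about $n^{\beta_j}$, and at each distance the channels still present will share the available angle in proportion to the $x_j$.
With $\beta_{N+1}=0$, put
\begin{equation}\label{eqnTimes}
\begin{gathered}
t_j=\frac1{2x_j}\sum_ix_i\min(\beta_i,\beta_j)=\sum_{k\ge j}(\beta_k-\beta_{k+1})\frac{X_k}{2x_j},\\
d_j=\beta_j+\gamma(1-t_j).
\end{gathered}
\end{equation}

\begin{Proposition}\label{propDomains}
Suppose that $\beta_1>\cdots>\beta_N>0$ and $0<\eps<\min_j(1-t_j)$.
For every $f_*$ in a dense subset of $S$, there are functions $f_n\in S$ converging to $f_*$, and points $z_{1,n},\dots,z_{N,n}\in\D$ converging to $N$ distinct points of $\T$, such that for all large $n$
\begin{equation}\label{eqnEvaluation}
n^{d_j-\eps}|p(z_{j,n})|\le\int|p|\,d\mu_{f_n,n},\qquad p\in\cP_{2N-1},\quad 1\le j\le N.
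\end{equation}
\end{Proposition}

\begin{proof}
Constants in this proof may depend on $f_*$ and on the given numbers.

\emph{The dense subset.}
Consider the $N$ rays $\arg w=2\pi X_j/X_N$.
We use those $f_*\in S$ whose image $\Omega_*$ coincides with the complement of these rays outside some disk $\{|w|\le e^{\xi_0}\}$.
To see that they are dense, let $f\in S$ map $\D$ onto the interior of an analytic Jordan curve.
Join this curve to infinity by $N$ disjoint arcs in its exterior which eventually follow the rays, and open a short gap in the curve between each two consecutive points of attachment.
The complement of the resulting set is simply connected.
As the gaps shrink, its Riemann map tends to $f$ by the Carath\'eodory kernel theorem.
A positive dilation restores the normalization and preserves the rays.

Fix such an $f_*$.
The bisectors of the $N$ sectors between the rays define distinct prime ends of $\Omega_*$, so their preimages end at distinct points $\zeta_1,\dots,\zeta_N\in\T$ (see \cite[Ch.~2]{Pom92}).

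\emph{The channels.}
Let $Y(\xi)$ be the continuous function which equals $X_N$ for $\xi\le\beta_NL+1$, equals $X_k$ on $[\beta_{k+1}L+2,\beta_kL+1]$ for $k<N$, and is linear on the intervals between these.
The sets
$$
V_j=\{e^{\xi+i\theta}:\ \xi_0<\xi<\beta_jL+1,\ \ 2\pi X_{j-1}<\theta\,Y(\xi)<2\pi X_j\}
$$
are disjoint, because $Y\ge X_j$ in the range of $\xi$ used for $V_j$.
The central curve of $V_j$ is
$$
w_j(\xi)=\exp\big(\xi+i\pi(X_{j-1}+X_j)/Y(\xi)\big).
$$
Replace the part of $\Omega_*$ outside $\{|w|\le e^{\xi_0}\}$ by $V_1\cup\cdots\cup V_N$.
The resulting domain $\Omega'$ is homeomorphic to $\Omega_*$, and agrees with it in $\{|w|<e^{\beta_NL}\}$.

\emph{The ends of the channels.}
Let $\eta_j=e^{-(1-t_j-\eps)L}$ and
$$
A_j=\{\zeta:\ 1+\eta_j<|\zeta|<1+2\eta_j,\ \Re\zeta<0\}.
$$
The integral means of $|G'|$ decrease with the radius for $G\in\Sigma$, and we may replace $G(\zeta)$ by $-G(-\zeta)$.
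So Theorem \ref{thmCJ} provides $G_j\in\Sigma$ with
\begin{equation}\label{eqnPlug}
\int_{A_j}|G_j'|\,dA\ge\eta_j^{1-\gamma+o(1)} .
\end{equation}
The set $K_j$ omitted by $G_j$ lies in $\{|w|\le2\}$, and hence $|G_j(\zeta)-\zeta|\le3$ by the maximum principle.

Put $P_j(w)=w_j(\beta_jL)(1+c_1w)$, where the constant $c_1>0$ is so small that $P_j$ maps $\{|w|\le10\}$ into the part of $V_j$ where $|\xi-\beta_jL|<\frac12$.
For each $j$, remove from $\Omega'$ the set $P_j(K_j)$ together with the curve $P_j(G_j(s))$, $s>1$, stopped when it first meets $\partial V_j$.
The removed set is a continuum contained in $P_j(\{\Re w\ge-2\})$, and therefore in the region $\xi>\beta_jL-\frac12$.
It meets the complement of $\Omega'$.
So the component $\Omega_n$ of what remains which contains $0$ is simply connected.
Let $g_n:\D\to\Omega_n$ be the Riemann map with $g_n(0)=0$ and $g_n'(0)>0$.
The kernel theorem gives $g_n\to f_*$, and we set $f_n=g_n/g_n'(0)$.

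\emph{Hyperbolic distances.}
We claim that $W_j=P_j(G_j(A_j))$ lies in $\Omega_n$, within hyperbolic distance $(1-\eps+o(1))L$ of the origin.
We describe a path in four parts.

First go from $0$ to $w_j(\xi_0+1)$ along a fixed path, which has bounded hyperbolic length.

Next follow the central curve to $w_j(\beta_jL-1)$.
In the coordinate $\xi+i\theta$, this curve stays at distance at least $c$ from the boundary, so the hyperbolic density along it is bounded.
For each $k\ge j$, it runs along the middle of a rectangle of width $2\pi x_j/X_k$ and length $(\beta_k-\beta_{k+1})L+O(1)$.
The density on the middle line of a strip of width $b$ is $\pi/b$.
So the density on this part of the curve is at most $X_k/(2x_j)+o(1)$, except within distance $\sqrt L$ of the ends of the rectangle.
By \eqref{eqnTimes}, the second part has length at most $t_jL+o(L)$.

Then continue radially to $P_j(-6)$, and along a segment to $P_j(G_j(-6))$.
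This part lies in $P_j(\{\Re w\le-3\})$.
It has Euclidean length at most $Ce^{\beta_jL}$ and distance at least $ce^{\beta_jL}$ from the boundary, so its hyperbolic length is bounded.

Finally, $P_j\circ G_j$ maps the slit annulus $U=\{1<|\zeta|<7\}\setminus(1,7)$ into $\Omega_n$.
For $\zeta\in A_j$, the disk of radius $1$ about $2\zeta/|\zeta|$ lies in $U$.
Hence the distance in $U$ from $-6$ to $\zeta$ is at most $\log(1/\eta_j)+C$.
Adding the four lengths proves the claim.
In particular, $Z_j=g_n^{-1}(W_j)$ lies in $\{|z|<r\}$ when $n$ is large.

\emph{The position of $Z_j$.}
By Beurling's projection theorem, Brownian motion started at $0$ reaches $\{|w|\ge\rho\}$ before leaving $\Omega_n$ with probability at most $C\rho^{-1/2}$.
In $\D$, it meets a given curve of diameter $d$ with probability at least $cd$ (see \cite[Ch.~III]{GM05} for these estimates).
Thus every curve in $\Omega_n\cap\{|w|\ge\rho\}$ has a preimage of diameter at most $C\rho^{-1/2}$.
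Applying this to the paths above, we see that for fixed large $\rho$ the set $Z_j$ lies within $C\rho^{-1/2}$ of $g_n^{-1}(w_j(\log\rho))$.
For large $n$ the point $w_j(\log\rho)$ is a fixed point of the $j$-th bisector.
Letting $n\to\infty$ and then $\rho\to\infty$, we conclude that $Z_j$ shrinks to $\zeta_j$.

\emph{The mass of $Z_j$.}
Let $d\nu=2|g_n'(z)|(1-|z|^2)^{-1}dA(z)$.
Then $\nu(Z_j)$ is the area integral over $W_j$ of the hyperbolic density of $\Omega_n$, and this density is at least $1/(2\dist(\cdot,\partial\Omega_n))$.
The Schwarz--Pick lemma, applied to $1/G_j^{-1}$, gives
$$
\dist(G_j(\zeta),K_j)\le(|\zeta|^2-1)|G_j'(\zeta)|.
$$
Together with \eqref{eqnPlug}, this shows that for large $n$
$$
\nu(Z_j)\ge\frac{ce^{\beta_jL}}{\eta_j}\int_{A_j}|G_j'|\,dA\ge n^{d_j-\eps/2}.
$$

Apply the first claim of Lemma \ref{lemSelect} to $\cP_{2N-1}$ and the restriction of $\nu$ to $Z_j$, with $q=1$.
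It gives a point $z_{j,n}\in Z_j$ with $\Lambda(z_{j,n})\le2N/\nu(Z_j)$.
Since the integral means of $|pg_n'|$ increase with the radius, every $p\in\cP_{2N-1}$ satisfies
$$
\nu(Z_j)\,|p(z_{j,n})|\le2N\int_{|z|<r}|p|\,d\nu\le CL\int|p|\,d\mu_{f_n,n}.
$$
This implies \eqref{eqnEvaluation} for large $n$.
\end{proof}

For the perturbation it matters that Hankel matrices are symmetric.

\begin{Lemma}\label{lemMatrix}
For every complex symmetric $N\times N$ matrix $A$ there is a $\theta\in\overline\D^N$ such that
$$
|\det(A+\diag\theta)|\ge1\qquad\text{and}\qquad\|(A+\diag\theta)^{-1}\|\le\sqrt2\,N .
$$
\end{Lemma}

\begin{proof}
The polynomial $Q(\theta)=\det(A+\diag\theta)$ is affine in each variable, and the coefficient of $\theta_1\cdots\theta_N$ is $1$.
Let $\theta$ maximize $|Q|$ on $\overline\D^N$.
By Cauchy's estimates, $|Q(\theta)|\ge1$.
They also bound $|\partial_iQ(\theta)|$ and $|\partial_i\partial_jQ(\theta)|$ by $|Q(\theta)|$, since these derivatives do not depend on the variables of differentiation.
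For the symmetric matrix $B=(A+\diag\theta)^{-1}$, this says that $|B_{ii}|\le1$ and $|B_{ii}B_{jj}-B_{ij}^2|\le1$.
Hence all entries of $B$ have modulus at most $\sqrt2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmSharp}]
By Theorem \ref{thmUpper}, we only need lower bounds for the two upper limits.
Consider first the situation of Proposition \ref{propDomains}.
By \eqref{eqnEvaluation}, the Hahn--Banach theorem and complex conjugation, there are functions $\psi_j$ with $\|\psi_j\|_\infty\le1$ and
$$
\int\bar\zeta^k\psi_j\,d\mu_{f_n,n}=n^{d_j-\eps}\,\bar z_{j,n}^{\,k},\qquad0\le k\le2N-2.
$$
For $\theta\in\overline\D^N$, apply Proposition \ref{propLinear}(2) to $f_n$ with $\psi=(NC_0)^{-1}\zeta^n\sum_j\theta_j\psi_j$.
We obtain $\tilde f_n\in S$ whose Hankel matrix has the form
$$
H_N(n)=M^{\mathsf T}(A+\diag\theta)M,\qquad M_{jk}=\Big(\frac{n^{d_j-1-\eps}}{NC_0}\Big)^{1/2}\bar z_{j,n}^{\,k},
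$$
where $1\le j\le N$, $0\le k<N$, and $A$ is symmetric and independent of $\theta$.
The Vandermonde matrices $(\bar z_{j,n}^{\,k})$ converge to an invertible matrix.
So the choice of $\theta$ in Lemma \ref{lemMatrix} gives
$$
s_{\min}(H_N(n))\ge cn^{\min_jd_j-1-\eps},\qquad|\det H_N(n)|\ge cn^{\sum_j(d_j-1-\eps)} .
$$
The coefficients of $\tilde f_n$ converge to those of $f_*$, so $\tilde f_n\to f_*$ in the compact metrizable space $S$.

It follows that for each $n_0$, the open set of functions which satisfy
$$
s_{\min}(H_N(n))>n^{\min_jd_j-1-2\eps}\quad\text{and}\quad|\det H_N(n)|>n^{\sum_j(d_j-1-2\eps)}
$$
for some $n\ge n_0$ is dense in $S$.
By Baire's theorem, all $f$ in a residual set satisfy
\begin{equation}\label{eqnLower}
\begin{aligned}
\limsup_{n\to\infty}\frac{\log s_{\min}(H_N(n))}{\log n}&\ge\min_jd_j-1,\\
\limsup_{n\to\infty}\frac{\log|\det H_N(n)|}{\log n}&\ge\sum_j(d_j-1).
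\end{aligned}
\end{equation}
This remains true if we only assume that $\beta_1\ge\cdots\ge\beta_N\ge0$ and $t_j\le1$.
Indeed, the numbers $(1-s)\beta_j+s^2(N+1-j)$ satisfy the strict inequalities for small $s>0$, and we may let $s\to0$ along a sequence.
It remains to choose the parameters.

For the least singular value, let $N=m+1$, and take $l$, $\tau$, $\delta=\delta(\gamma)$ and $x_j$ from \eqref{eqnDelta} and \eqref{eqnWeights} with $y=\gamma$.
Put $b_j=\delta\tau^{2(N-j)}$, so that $b_l=2/l-\gamma$.
Define
$$
u_j=\begin{cases}1,&j\le l,\\ \tau b_j/\gamma,&j>l,\end{cases}
\qquad\qquad\beta_j=\delta+\gamma u_j .
$$
If $N\ge5$, then $u_5=(\frac12-\gamma)/(\tau\gamma)\le1$, because $\gamma\ge2/9$ by \eqref{eqnGamma}.
So the sequence $u_j$ is nonincreasing.
For $i>l$ we have $\gamma u_ix_i=b_{i-1}X_{i-1}-b_iX_i$.
Summing these identities gives, for $j\ge l$,
$$
\sum_ix_i\min(\beta_i,\beta_j)=\delta X_N+\gamma u_jX_j+\sum_{i>j}\gamma u_ix_i=(b_j+\gamma u_j)X_j .
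$$
For $j=l$ the right side equals $2$, so $t_1=\cdots=t_l=1$.
For $j>l$ it equals $\tau b_j(X_{j-1}+X_j)=2x_ju_j$.
Thus $t_j=u_j\le1$ for all $j$, and every $d_j$ equals $\gamma+\delta=\alpha_m+1$.

For the determinant, take $x_j=\sqrt j-\sqrt{j-1}$ and
$$
\beta_1=6-3\sqrt2,\qquad\beta_2=2-\sqrt2,\qquad\beta_3=\cdots=\beta_N=0 .
$$
Then $t_1=t_2=1$ and $t_j=0$ for $j\ge3$, so that $\sum_j(d_j-1)=\omega_N$.
In both cases \eqref{eqnLower} gives the required lower bound.
\end{proof}

\begin{Remark}
The numerical bounds \eqref{eqnGamma} only locate the point at which the formula for $\alpha_m$ changes.
Without them, the same proofs show that the best exponent is $\gamma+\delta(\gamma)-1$, provided that the number $4$ in \eqref{eqnDelta} is replaced by the integer in $[\frac1\gamma-\frac12,\frac1\gamma+\frac12)$.
In particular, the error $O(n^{-1/3})$ for $m=2$ requires only $\gamma<2/5$, and the error $O(n^{-1/2})$ for $m=3$ requires only $\gamma<2/7$.
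\end{Remark}

\begin{Question}
Does Theorem \ref{thmMain}(1) hold with $\eps=0$ for some $m\ge4$?
\end{Question}

\end{document}
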